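\documentclass[11pt,a4paper,reqno]{amsproc}
\usepackage{amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\SO}{\mathcal{S}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\dep}{dep}
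\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Orthogonality catastrophe for interacting fermions]{Anderson's orthogonality catastrophe for interacting fermions in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a power-law upper bound on the ground-state overlap of two interacting one-dimensional Fermi systems that differ by an impenetrable impurity. The interaction has finite range, but its sign, shape and strength are arbitrary. The decay exponent is a universal constant. In the continuum, the bound holds at every Fermi energy at which the gas is not empty. On the lattice, where the impurity is a cut bond, it holds at almost every Fermi energy at which the system is compressible. For one impurity in a box, the overlap is averaged over the positions of the two walls. For two impurities on a ring, no average is needed. The proof uses neither integrability nor an expansion, and it does not assume Luttinger-liquid behaviour.
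\end{abstract}

\maketitle

\section{Introduction}

A local perturbation rearranges a Fermi sea on all length scales. Anderson \cite{And67a,And67b} found that the ground states $\Phi_L$ and $\Psi_L$ without and with the perturbation, in a container of size $L$, therefore become orthogonal at a polynomial rate,
\begin{equation}\label{aoc}
 |\langle\Phi_L,\Psi_L\rangle|\approx L^{-\gamma/2}.
\end{equation}
This is Anderson's orthogonality catastrophe (AOC). It underlies the theory of X-ray edges and of tunnelling into small conductors, where it is applied to electrons that interact with each other.

The mathematical theory of AOC has been developed for non-interacting particles. Gebert, K\"uttler and M\"uller \cite{GKM} proved the upper bound in \eqref{aoc} in every dimension, for almost every Fermi energy and along subsequences of lengths. Their exponent was improved in \cite{GKMO}. We refer to \cite{KOS} for one dimension, to \cite{Geb} for the exact exponent of a point impurity, and to \cite{DGM} for localised systems. All these works start from the representation of the overlap as a determinant of one-particle overlaps, which is lost once the particles interact.

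In one dimension there is a definite prediction for interacting systems. According to Kane and Fisher \cite{KF}, repulsion makes every back-scattering impurity act as an impenetrable wall at low energies. Such a wall should contribute $1/8$ to $\gamma$ in a spinless Luttinger liquid, whatever the coupling \cite{Gog,Pro,KMG,AL}. The prediction was disputed in \cite{OF} and confirmed for the bosonised model at one coupling in \cite{KEG}. Dubail and St\'ephan \cite{DS} call the squared overlap for a cut chain the \emph{bipartite fidelity}. They predict that $\gamma$ is one eighth of the central charge at a conformal critical point. Exact computations exist for particular integrable models, see e.g.\ \cite{Wes,HL,Ors}. We know of no published proof of a power law for a non-integrable interacting gas.

This paper proves the upper bound in \eqref{aoc} for an impenetrable impurity and \emph{every} bounded finite-range interaction, with an exponent that does not depend on the model. In particular, AOC does not require a Fermi surface or a conformal scaling limit. On the lattice, positive compressibility takes over the part played by absolutely continuous spectrum in \cite{GKM}. Our exponent is far below $1/8$, and we do not treat penetrable impurities.

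The argument concerns only the distribution of the particle positions. Suppose the overlap is at least $L^{-c}$ with $c$ small. After conditioning on an event of polynomially small probability, the particles to the left and to the right of the impurity then share only of order $c\ln L$ units of information. There are of order $\ln L$ length scales, so one of them carries almost none. On that scale the gas has to behave like a perfect crystal, whose position can be read off without error from any short piece. This is impossible in the continuum, and on the lattice it forces a rational density.

That particle conservation and translation invariance obstruct the splitting of a chain goes back to Lieb, Schultz and Mattis \cite{LSM}, see also \cite{OYA}. The closest antecedents of our argument are the qualitative theorems of Matsui \cite{Mat} on the split property and of Aizenman, Goldstein and Lebowitz \cite{AGL} on bounded number fluctuations. The selection of a scale follows the use of entropy increments in \cite{HS,Tao}. The heuristic that a continuous order parameter costs a logarithm of entropy appears in \cite{MG}.

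Section~\ref{sec:main} states the results. Section~\ref{sec:proof} derives them from an entropy bound, Proposition~\ref{prop:core}, and from a density estimate, Lemma~\ref{lem:regular}. These two are proved in Sections~\ref{sec:core} and~\ref{sec:regular}.

\section{Main results}\label{sec:main}

We begin with the continuum. For a bounded open interval $\Lambda$ and a number $\mathsf{s}\in\N$ of spin states, let
\begin{equation}
 H_\Lambda:=-\sum_j\partial_{x_j}^2+\sum_{i<j}w(x_i-x_j)
\end{equation}
act on the fermionic Fock space over $L^2(\Lambda)\otimes\mathbb{C}^{\mathsf{s}}$, with Dirichlet boundary conditions. We assume that, for some $r_0>0$,
\begin{equation}\label{A}\tag{\textbf{A}}
 w\in L^\infty(\R)\text{ is real and even},\qquad \supp w\subseteq[-r_0,r_0].
\end{equation}
Let $\Nn$ be the number operator, fix a Fermi energy $E\in\R$, and put
\begin{equation}\label{Omega}
 \Omega_\ell(E):=\min\sigma\bigl(H_{(0,\ell)}-E\Nn\bigr).
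\end{equation}
The kinetic energy of $n$ fermions in $(0,\ell)$ grows like $n^3$, and the interaction at most like $n^2$. So \eqref{Omega} is an eigenvalue, attained at some particle number $N_\ell$. For every $n$ we fix a normalised $n$-particle ground state $\Phi^n_\ell$ of $H_{(0,\ell)}$. In case of degeneracy, $N_\ell$ and $\Phi_\ell^n$ may be chosen in any way that is measurable in $\ell$.

The container is the interval $(-a,b)$ with $a,b>0$. The unperturbed ground state $\Phi_{a,b}$ is the translate of $\Phi_{a+b}^{N_{a+b}}$ to this interval.

The impurity is the hard-core potential that equals $+\infty$ on $[0,r_0]$ and vanishes elsewhere. The perturbed Hamiltonian $H'$ is then the sum of the Hamiltonians of the compartments $(-a,0)$ and $(r_0,b)$, and it conserves the number of particles in each. For $k,k'\in\Z$, its ground state with $N_a+k$ particles on the left and $N_{b-r_0}+k'$ on the right is the antisymmetrised product
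\begin{equation}
 \Psi_{a,b}^{k,k'}:=\Phi_a^{N_a+k}\wedge\Phi_{b-r_0}^{N_{b-r_0}+k'},
\end{equation}
with each factor translated to its compartment. We set it to zero if one of the factors does not exist.

The vector $\Psi^{0,0}_{a,b}$ is a ground state of $H'-E\Nn$. It may be orthogonal to $\Phi_{a,b}$ merely because the impurity has expelled some particles. We therefore allow particles to be added to or removed from either compartment, and we take the largest resulting overlap. With
\begin{equation}
 \gamma:=10^{-16},
\end{equation}
the \emph{ground-state overlap} is
\begin{equation}\label{S}
 \SO_{a,b}(E):=\max\Bigl\{\bigl|\bigl\langle\Phi_{a,b},\Psi_{a,b}^{k,k'}\bigr\rangle\bigr|:\ |k|,|k'|\le(a+b)^{\gamma/2}\Bigr\}.
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{A}, and let $E\in\R$ be such that $\Omega_\ell(E)<0$ for some $\ell>0$. Then there is $C<\infty$ such that for all $L\ge1$
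\begin{equation}\label{main}
 \frac1{L^2}\int_0^L\!\dd a\int_0^L\!\dd b\;\SO_{a,b}(E)\le C\,L^{-\gamma/2}.
\end{equation}
\end{theorem}

\begin{remarks}\label{rem:main}
\begin{enumerate}
\item Every $E>0$ satisfies the hypothesis, as a one-particle trial state shows. If the hypothesis fails, the vacuum is a ground state both with and without the impurity, and there is no catastrophe.

\item Let $L_n=2^n$. Multiplying \eqref{main} by $n^{-2}L_n^{\gamma/2}$ and summing over $n$ gives
\begin{equation*}
 \limsup_{n\to\infty}\frac{\ln\SO_{\alpha L_n,\beta L_n}(E)}{\ln L_n}\le-\frac\gamma2
\end{equation*}
for Lebesgue-a.e.\ $(\alpha,\beta)\in(0,1]^2$. This has the form of the main theorem of \cite{GKM}. The exceptional null set now consists of containers instead of Fermi energies.

\item\label{rem:number} In \cite{GKM} both systems have the same total particle number. The corresponding ground state of $H'$ is covered by \eqref{S} whenever its values of $|k|$ and $|k'|$ are at most $(a+b)^{\gamma/2}$. Without interaction they are bounded, by eigenvalue interlacing. For general $w$ we do not prove such a bound, which would be a many-body version of the estimate on the spectral shift function needed in \cite{GKM}. Theorem~\ref{thm:ring} below is free of this restriction.

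\item We have not tried to optimise $\gamma$. The point is that it is positive and independent of $w$, $\mathsf{s}$ and $E$. The constant $C$ depends on the model.

\item No such model-independent statement is expected for all penetrable impurities, because attraction is predicted to suppress their back-scattering at low energies \cite{KF}.
\end{enumerate}
\end{remarks}

Next we consider fermions on $\Z$ with $\mathsf{s}$ orbitals per site. For finite $\Lambda\subset\Z$ let $H_\Lambda:=\sum_{X\subseteq\Lambda}h_X$. Here $h_X$ is a self-adjoint polynomial in the creation and annihilation operators at the sites of $X$, and
\begin{equation}\label{Ap}\tag{\textbf{A}$'$}
 \begin{gathered}
 [h_X,\Nn]=0,\qquad h_{X+1}\text{ is the translate of }h_X,\\
 h_X=0\ \text{ if }\operatorname{diam}X>r_0 .
 \end{gathered}
\end{equation}
This includes Hubbard chains and ladders with arbitrary couplings. The perturbation removes all $h_X$ for which $X$ meets both $\{x\le0\}$ and $\{x\ge1\}$. It is bounded and local.

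For $a,b\in\N$ we define $\SO_{a,b}(E)$ as before, now with the compartments $\{-a+1,\dots,0\}$ and $\{1,\dots,b\}$ of lengths $a$ and $b$. The pressure $p(E):=-\lim_{\ell\to\infty}\Omega_\ell(E)/\ell$ exists and is convex. Its right derivative $\varrho(E)\in[0,\mathsf{s}]$ is the particle density, and $\varrho'(E)$ is the compressibility.

\medskip\noindent
\textbf{Theorem~\ref{thm:main}$'$.} \emph{Assume \eqref{Ap}. Suppose that $\varrho$ is differentiable at $E$ and that}
\begin{equation}\label{dioph}
 \inf_{q\in\N,\;n\in\Z}q^2\,|q\varrho(E)-n|>0 .
\end{equation}
\emph{Then there is $C<\infty$ such that for all $L\in\N$}
\begin{equation}
 \frac1{L^2}\sum_{a,b=1}^L\SO_{a,b}(E)\le C\,L^{-\gamma/2}.
\end{equation}
\emph{The hypotheses hold for Lebesgue-a.e.\ $E$ with $\varrho'(E)>0$.}
\medskip

Some condition on the density is necessary: for large $E$ all orbitals are filled, and the overlap equals one.

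Finally, we replace the box by a ring of circumference $\ell>2r_0$, with periodic boundary conditions. Two impurities divide the ring into two compartments. The ground space of the perturbed Hamiltonian, at any given total particle number, then has a basis of antisymmetrised products. In this geometry we need no average, and no restriction on particle numbers.

\begin{theorem}\label{thm:ring}
Assume the situation of Theorem~\ref{thm:main} or~\ref{thm:main}$'$. There is $C<\infty$ with the following property. Let $\Phi$ be a normalised ground state of $H-E\Nn$ on the ring which is an eigenvector of $\Nn$ and of the translations. Let $0<a<\ell$, and let $\Psi$ be the antisymmetrised product of any two normalised states with definite particle numbers in the arcs $(0,a]$ and $(a,\ell]$. Then
\begin{equation}
 |\langle\Phi,\Psi\rangle|\le C\,\min\{a,\ell-a\}^{-\gamma/2}.
\end{equation}
\end{theorem}

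\section{Proof of Theorems \ref{thm:main}, \ref{thm:main}$'$ and \ref{thm:ring}}\label{sec:proof}

We treat both settings together and write $\X$ for $\R$ or $\Z$. Intervals are of the form $(u,v]\cap\X$ with $u,v\in\X$, and we omit ``$\cap\,\X$''. Lengths $|A|$, integrals and uniform distributions refer to Lebesgue measure or counting measure, respectively.

A \emph{configuration} $\omega$ is a locally finite counting measure on $\X$. We write $\omega(A)$ for the number of its points in $A$, and $\omega_A$, $\omega_{\le u}$, $\omega_{>u}$ for its restrictions. Its translate by $-u$ is $\omega-u$.

A normalised state $\Phi$ determines the law $P_\Phi$ of the configuration of particle positions. The \emph{affinity} of two probability measures is $\aff(P,Q):=\int\sqrt{\dd P\,\dd Q}$. The first step replaces the use of Hadamard's inequality in \cite{And67a,GKM}.

\begin{lemma}\label{lem:aff}
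We have $|\langle\Phi,\Psi\rangle|\le\aff(P_\Phi,P_\Psi)$. If $\Psi=\Psi_1\wedge\Psi_2$ for states with definite particle numbers in disjoint regions, then $P_\Psi=P_{\Psi_1}\otimes P_{\Psi_2}$.
\end{lemma}

\begin{proof}
Fock space is a direct integral over position configurations, with the spin variables in the fibres. The first claim is the Cauchy--Schwarz inequality in each fibre. For the second, note that the fibre norm of $\Psi$ at a configuration is the product of the fibre norms of $\Psi_1$ and $\Psi_2$ at its two restrictions.
\end{proof}

The following definition contains everything we need to know about the unperturbed ground state.

\begin{definition}\label{def:regular}
Let $K\ge1$. A law $P$ of configurations in $(0,\ell]$ is \emph{$K$-regular} if the total number of points is almost surely constant and the following holds for all intervals $A\subseteq(0,\ell]$.
\begin{enumerate}
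\item If $\X=\R$, then the positions have a Lebesgue density and
\[
 P\bigl(\omega(A)=0\bigr)\le K/|A|.
\]
\item If $\X=\Z$, then no site carries more than $K$ points and
\[
 \int\dd P\,\bigl(\omega(A)-\varrho|A|\bigr)^2\le K|A|.
\]
Here $\varrho\in[0,K]$ is a fixed number with $|q\varrho-n|\ge K^{-1}q^{-2}$ for all $q\in\N$ and $n\in\Z$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:regular}
In the situation of Theorem~\ref{thm:main} or~\ref{thm:main}$'$, there is $K$ such that the position laws of all the states $\Phi_\ell^{N_\ell}$, and of all the states $\Phi$ in Theorem~\ref{thm:ring}, are $K$-regular.
\end{lemma}

The proof is given in Section~\ref{sec:regular}.

We recall some standard facts about the relative entropy $D$ and the mutual information $I$, see e.g.\ \cite{Gray}. We write $m_U$ for the law of $U$ under $m$, and $D(m\|m';U):=D(m_U\|m'_U)$. The norm $\|m\|$ of a signed measure is half the total mass of $|m|$.

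Both $D$ and $I$ are non-negative, obey the chain rule, and do not increase when a variable is replaced by a function of it. Pinsker's inequality gives $\|m-m'\|\le D(m\|m')^{1/2}$. If $m\le\e^\lambda m'$ and $m'$ has mass at most one, then $D(m\|m')\le\lambda$. If, in addition, $m'$ makes $U$ and $V$ conditionally independent given $W$, then $I_m(U:V\,|\,W)\le\lambda$. We will also use the following instance of the chain rule, in which $m'(U|V)$ is a regular conditional law:
\begin{multline}\label{chain}
 D\bigl(m_{U,V,W}\,\big\|\,m_{V,W}\otimes m'(U|V)\bigr)\\
 =I_m(U:W\,|\,V)+D(m\|m';U,V)-D(m\|m';V).
\end{multline}

The next proposition is the heart of the paper. It says that a regular gas cannot be cut cheaply at a place whose position is hard to recognise from its surroundings. We set
\begin{equation}
 c:=10^{-14},\qquad W_x:=\bigl(x-\sqrt L,\,x+\sqrt L\,\bigr]\cap\X .
\end{equation}

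\begin{proposition}\label{prop:core}
For every $K$ there is $L_0$ such that the following holds for $L_0\le L\in\X$. Let $\PP$ be a law of triples $(\ell,x,\omega)$ under which
\begin{itemize}
\item $x$ is uniform on $(0,L]$ and independent of $(\ell,\omega)$, and
\item given $\ell$, the configuration $\omega$ has a $K$-regular law $P_\ell$ on $(0,\ell]$.
\end{itemize}
Let $\QQ$ be a second law of $(\ell,x,\omega)$, and let $\nu=\nu_{\ell,x}$ be the law of $\omega$ given $(\ell,x)$ under $\QQ$. Let $R$ be a translation-invariant law of configurations on $\X$. Suppose that
\begin{gather}
 \QQ\le\e^\lambda\,\PP\quad\text{and}\quad\sqrt L\le x\le\ell-\sqrt L\quad\QQ\text{-a.s.},\label{Ha}\\
 \EE_\QQ\,I_\nu(\omega_{\le x}:\omega_{>x})\le\lambda,\label{Hb}\\
 \EE_\QQ\,D(\nu\|R;\omega_{W_x})\le\lambda.\label{Hc}
\end{gather}
Then $\lambda>c\ln L$.
\end{proposition}

We defer the proof to Section~\ref{sec:core}, and first deduce bounds on affinities.

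\begin{theorem}\label{thm:aff}
For every $K$ there is $C<\infty$ such that the following holds.
\begin{enumerate}
\item Let $P_\ell$, $Q_a^-$ and $Q_b^+$ be measurable families of laws of configurations in $(0,\ell]$, $(-a,0]$ and $(0,b]$, respectively. Suppose that every $P_\ell$ is $K$-regular, and let $P_{a,b}$ be the translate of $P_{a+b}$ to $(-a,b]$. Then, for $1\le L\in\X$,
\begin{equation}\label{affbox}
 \frac1{L^2}\int_{(0,L]^2}\dd a\,\dd b\;\aff\bigl(P_{a,b},Q_a^-\otimes Q_b^+\bigr)\le C\,L^{-c/48}.
\end{equation}
\item Let $P$ be a $K$-regular law on $(0,\ell]$ which is invariant under translations modulo $\ell$. Let $Q$ and $Q'$ be any laws on $(0,a]$ and $(a,\ell]$, and put $L:=\min\{a,\ell-a\}$. Then $\aff(P,Q\otimes Q')\le C\,L^{-c/16}$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $L$ is large. We start with a general observation. For probability measures $P,Q$ and $\delta>0$, let $G$ be the event that the density of the $P$-absolutely continuous part of $Q$ is at least $\delta$. Splitting the affinity along $G$ and using the Cauchy--Schwarz inequality, we get
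\begin{equation}\label{G}
 \aff(P,Q)\le\sqrt\delta+\sqrt{P(G)}\qquad\text{and}\qquad 1_GP\le\delta^{-1}Q .
\end{equation}

(i) Write the left-hand side of \eqref{affbox} as $2\sqrt\delta$. We may assume $\delta\ge24L^{-1/2}$, since otherwise there is nothing to prove. Let $G_{a,b}$ be the event in \eqref{G} for the pair $P_{a,b}$ and $Q_a^-\otimes Q_b^+$. By Jensen's inequality, the average of $P_{a,b}(G_{a,b})$ over $(0,L]^2$ is at least $\delta$.

We first show that many configurations can be cut in three places at once. For a configuration $\omega$ in $(0,\ell]$ let
\[
 \mathcal{C}:=\bigl\{x:\ (x,\ell-x)\in(0,L]^2,\ \ \omega-x\in G_{x,\ell-x}\bigr\}.
\]
Then $|\mathcal{C}|\le L$. If $\ell$ is uniform on $(0,2L]$ and $\omega$ has law $P_\ell$, the mean of $|\mathcal{C}|$ is at least $\delta L/2$. Hence $|\mathcal{C}|\ge\delta L/4$ with probability at least $\delta/4$. In that case, divide $\mathcal{C}$ into five consecutive parts, each of size at least $\delta L/24\ge\sqrt L$. Points $x_1,x,x_2$ taken from the first, third and fifth part have mutual distances at least $\sqrt L$.

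We pass to the variables $a=x$, $b=\ell-x$, $y_1=x-x_1$ and $y_2=x_2-x$. Let them be independent and uniform on $(0,L]$, and let $\omega$ have law $P_{a+b}$. By the preceding count, the event
\[
 F:=\bigl\{y_1,y_2\ge\sqrt L\ \text{ and }\ x-y_1,\;x,\;x+y_2\in\mathcal{C}\bigr\}
\]
has probability at least
\[
 L^{-4}\cdot2L\cdot\frac\delta4\Bigl(\frac{\delta L}{24}\Bigr)^3\ge\e^{-\lambda_0},\qquad\lambda_0:=4\ln\frac{24}\delta .
\]
Let $\QQ$ be the law conditioned on $F$. Let $\PP$ be as in Proposition~\ref{prop:core}, with $\ell$ uniform on $(0,2L]$. We verify \eqref{Ha}--\eqref{Hc} with $\lambda=6\lambda_0$.

Condition \eqref{Ha} holds because the law of $(\ell,x,\omega)$ under $\QQ$ is at most $2\e^{\lambda_0}\PP$.

Next we use $x\in\mathcal{C}$. By \eqref{G}, the $\QQ$-law of $(a,b,\omega-x)$ is at most $\e^{2\lambda_0}$ times the law under which $(a,b)$ is uniform and the configuration has law $Q_a^-\otimes Q_b^+$. This gives \eqref{Hb}.

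For \eqref{Hc}, put $\xi:=\omega_{W_x}-x$. On $F$, the window $W_x$ lies to the right of $x-y_1\in\mathcal{C}$. In the product measure belonging to this cut, the law of $\xi$ is determined by $Q^+_{b+y_1}$ and $y_1$, and does not depend on $a$. We apply \eqref{G} at this cut and integrate over $y_1$ and $y_2$. It follows that the $\QQ$-law of $(a,b,\xi)$ is at most $\e^{2\lambda_0}$ times the product of the uniform law of $a$ and a measure of mass at most one in $(b,\xi)$. Hence $I_\QQ(a:b,\xi)\le2\lambda_0$. The cut at $x+y_2$ gives $I_\QQ(b:a,\xi)\le2\lambda_0$ in the same way. Therefore
\begin{equation}\label{unreadable}
 I_\QQ(a,b:\xi)=I_\QQ(a:\xi)+I_\QQ(b:\xi\,|\,a)\le4\lambda_0 .
\end{equation}

To define $R$, choose $(\ell,x)$ uniformly from $\{0<x\le\ell\le2L\}$, a set of size at most $3L^2$. Draw $\omega$ from $P_\ell$, extend it periodically, and translate it by $-x$. The resulting law $R$ is translation invariant. Moreover, $\QQ_\xi$ is at most $3\e^{\lambda_0}$ times the restriction $R_{W_0}$ of $R$ to $W_0$. Together with \eqref{unreadable}, this yields
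\[
 \EE_\QQ\,D(\nu\|R;\omega_{W_x})=I_\QQ(a,b:\xi)+D(\QQ_\xi\|R_{W_0})\le5\lambda_0+\ln3\le6\lambda_0 .
\]
Proposition~\ref{prop:core} now gives $6\lambda_0>c\ln L$. So $\delta\le24L^{-c/24}$, which is \eqref{affbox}.

(ii) Write the affinity as $2\sqrt\delta$. We may assume $\delta^2\ge8L^{-1/2}$. The event $G$ in \eqref{G} has $P(G)\ge\delta$. Let $G_x$ be its translate by $x$ modulo $\ell$. The Cauchy--Schwarz inequality and translation invariance give
\[
 L^2\delta^2\le\int_{(0,L]^2}\dd u\,\dd v\;P(G_u\cap G_v)\le L+2L\int_{(0,L]}\dd x\;P(G\cap G_x).
\]
Let $\PP$ be as in Proposition~\ref{prop:core}, with $\ell$ fixed and $P_\ell=P$. Then the event $\{x\ge\sqrt L,\ \omega\in G\cap G_x\}$ has probability at least $\delta^2/4=:\e^{-\lambda_0}$. Let $\QQ$ be $\PP$ conditioned on this event, and let $R$ be the periodic extension of $P$. Then \eqref{Ha} and \eqref{Hc} hold with $\lambda_0$ in place of $\lambda$.

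Let $X_1,\dots,X_4$ be the restrictions of $\omega$ to $(0,x]$, $(x,a]$, $(a,a+x]$ and $(a+x,\ell]$. The chain rule gives
\begin{align*}
 I_\nu(X_1:X_2,X_3,X_4)&=I_\nu(X_1:X_3,X_4)+I_\nu(X_1:X_2\,|\,X_3,X_4)\\
 &\le I_\nu(X_1,X_2:X_3,X_4)+I_\nu(X_1,X_4:X_2,X_3).
\end{align*}
By \eqref{G} and its translate, each of the last two terms has expectation at most $2\lambda_0$. Thus Proposition~\ref{prop:core} applies with $\lambda=4\lambda_0$ and gives $\delta\le2L^{-c/8}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:main}$'$ and~\ref{thm:ring}]
Fix $k,k'\in\Z$. Let $P_\ell$ be the position law of $\Phi_\ell^{N_\ell}$. Let $Q_a^-$ and $Q_b^+$ be the position laws of the two factors of $\Psi_{a,b}^{k,k'}$, chosen arbitrarily where a factor does not exist. By Lemmas~\ref{lem:aff} and~\ref{lem:regular} and Theorem~\ref{thm:aff}(i), the average of $|\langle\Phi_{a,b},\Psi_{a,b}^{k,k'}\rangle|$ is at most $CL^{-c/48}$, uniformly in $k$ and $k'$. For $a,b\le L$, the maximum in \eqref{S} involves at most a constant times $L^\gamma$ pairs $(k,k')$. Since $\gamma-c/48\le-\gamma/2$, the bounds in Theorems~\ref{thm:main} and~\ref{thm:main}$'$ follow. Theorem~\ref{thm:ring} follows in the same way from Theorem~\ref{thm:aff}(ii).

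It remains to prove the last sentence of Theorem~\ref{thm:main}$'$. The densities that violate \eqref{dioph} form a Lebesgue null set $Z$. Since $\varrho$ is monotone, $\int_{\varrho^{-1}(U)}\varrho'\le|U|$ for every open interval $U$. Covering $Z$ by intervals of small total length shows that $\varrho'=0$ almost everywhere on $\varrho^{-1}(Z)$.
\end{proof}

\section{Proof of Proposition \ref{prop:core}}\label{sec:core}

We assume $\lambda\le c\ln L$ and derive a contradiction. Throughout, $L$ is large in terms of $K$, and $\EE$ is the expectation under $\QQ$. We set
\begin{equation}
 M:=80,\qquad\varepsilon:=200\,c,\qquad\eta:=3M\sqrt\varepsilon<4\cdot10^{-4}.
\end{equation}

\subsection{Choice of a scale}

For $r\le\sqrt L$, define the following functions of $(\ell,x)$:
\begin{align*}
 \Gamma_r&:=I_\nu(\omega_{\le x-r}:\omega_{>x})+I_\nu(\omega_{\le x}:\omega_{>x+r})\\
 &\qquad+D(\nu\|P_\ell;\omega_{\le x-r})+D(\nu\|P_\ell;\omega_{>x+r}),\\
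 \Gamma'_r&:=I_\nu(\omega_{\le x}:\omega_{(x,x+r]})+I_\nu(\omega_{(x-r,x]}:\omega_{>x})+D(\nu\|R;\omega_{(x-r,x+r]}).
\end{align*}
Each term of $\Gamma_r$ is non-increasing in $r$, and each term of $\Gamma'_r$ is non-decreasing. By \eqref{Ha}--\eqref{Hc}, each of the seven terms has expectation at most $\lambda$.

For $r$ a power of $M$, we call the intervals $(jr,(j+1)r]$, $j\in\Z$, the \emph{$r$-cells}. Let $L'\in[L,ML)$ be a power of $M$. Let $\PP'$ be defined like $\PP$, but with $x$ uniform on $(0,L']$, and put
\[
 h_r:=D\bigl(\QQ\,\|\,\PP';\ \ell,\ \omega,\ \text{the $r$-cell containing }x\bigr).
\]
This is non-increasing along the powers of $M$ and lies in $[0,\lambda+\ln M]$.

There are at least $\ln L/(5\ln M)$ powers $r$ of $M$ with $L^{1/4}\le r\le\sqrt L/M$. The increments of the eight monotone quantities telescope, and their total is at most $8\lambda+\ln M$. Hence one of these $r$ satisfies
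\begin{equation}\label{scale}
 \EE\,\Delta+h_r-h_{Mr}\le\varepsilon,\qquad\text{where}\quad\Delta:=\Gamma_r-\Gamma_{Mr}+\Gamma'_{Mr}-\Gamma'_r .
\end{equation}
We fix this $r$ from now on.

Let $J$ be the $Mr$-cell containing $x$. By \eqref{Ha}, $J\subseteq W_x\subseteq(0,\ell]$. Let $\iota\in\{1,\dots,M\}$ say which $r$-cell of $J$ contains $x$. Let $m$ be the $\QQ$-law of $(\ell,J,\omega)$, and let $m_i$ be the part of $m$ coming from the event $\{\iota=i\}$.

By the chain rule, $h_r-h_{Mr}$ is the relative entropy of the law of $(\ell,J,\omega,\iota)$ with respect to the product of $m$ and the uniform law. So Pinsker's inequality gives
\begin{equation}\label{digit}
 \|m-Mm_i\|\le M\sqrt\varepsilon\qquad\text{for }i=1,\dots,M .
\end{equation}
In words, the configuration hardly reveals in which of the $M$ cells the cut lies. We may therefore place the cut wherever it is useful. The next lemma makes this precise. We write $\mu$ for the law of $\omega$ given $(\ell,J)$ under $\QQ$.

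\begin{lemma}\label{lem:transfer}
Let $U$ and $V$ be functions of $(\ell,J,\omega)$, and let $\kappa$ be a probability kernel from $(\ell,J,V)$ to the values of $U$. Suppose there is an index $i$ such that
\[
 D(\nu_{U,V}\,\|\,\nu_V\otimes\kappa)\le\Delta\qquad\text{almost surely on }\{\iota=i\}.
\]
Then $\EE\,\|\mu(U|V)-\kappa\|\le\eta$.
\end{lemma}

\begin{proof}
For a signed measure $m'$ on the triples $(\ell,J,\omega)$, put
\[
 \Err(m'):=\|m'_{\ell,J,V,U}-m'_{\ell,J,V}\otimes\kappa\|.
\]
This is a seminorm, and $\Err(m')\le2\|m'\|$. Convexity, Pinsker's inequality and \eqref{scale} give $\Err(m_i)\le\EE\sqrt\Delta\le\sqrt\varepsilon$. By \eqref{digit},
\[
 \EE\,\|\mu(U|V)-\kappa\|=\Err(m)\le M\Err(m_i)+2M\sqrt\varepsilon\le\eta.\qedhere
\]
\end{proof}

\subsection{Two ways of predicting the configuration}

From now on, positions are measured from the left end of $J$, so that $J=(0,Mr]$. Put $g:=4r$. Every interval $B\subseteq J$ of length $g$ contains an $r$-cell all of whose points $x$ satisfy $(x-r,x+r]\subseteq B$. We call such a cell \emph{central} in $B$.

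Let $\phi(u):=\omega((-\infty,u])$. For an interval $A=(u,v]$, the \emph{labelled block} is
\[
 \widehat\omega_A:=\bigl(\phi(u),\ \omega_A-u\bigr).
\]
Its first entry is the \emph{label}. The labelled block is a function of $\omega_{\le v}$. It is also a function of $\ell$ and $\omega_{>u}$, because the total number of points is determined by $\ell$. This is where particle conservation enters.

We measure conditional dependence by
\begin{align*}
 \dep(U:V\,|\,W)&:=\EE\,\|\mu(U|V,W)-\mu(U|W)\|\\
 &\phantom{:}=\EE\,\|\mu(U,V|W)-\mu(U|W)\otimes\mu(V|W)\|.
\end{align*}
This is symmetric in $U$ and $V$. It does not increase if $U$ is replaced by a function of $(\ell,J,U)$.

\begin{lemma}\label{lem:predict}
\begin{enumerate}
\item Let $0\le y\le y'\le Mr$. Then
\begin{align*}
 \dep(\omega_{\le y'}:\omega_{>y'+g}\,|\,\omega_{\le y})&\le2\eta&&\text{if }y'+g\le Mr,\\
 \dep(\omega_{>y}:\omega_{\le y-g}\,|\,\omega_{>y'})&\le2\eta&&\text{if }y\ge g .
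\end{align*}
\item Let $A,B\subseteq J$ be disjoint intervals with $|B|=g$. There is a probability kernel $\kappa$ such that
\begin{align*}
 \EE\,\|\mu(\widehat\omega_A|\omega_{\le y})-\kappa(\widehat\omega_B)\|&\le\eta&&\text{if }B=(y-g,y]\text{ lies to the left of }A,\\
 \EE\,\|\mu(\widehat\omega_A|\omega_{>y})-\kappa(\widehat\omega_B)\|&\le\eta&&\text{if }B=(y,y+g]\text{ lies to the right of }A.
\end{align*}
The kernel commutes with adding an integer to the labels. It does not depend on $(\ell,J)$, and it does not change when $A$ and $B$ are translated together.
\end{enumerate}
\end{lemma}

\begin{proof}
In each part we prove the first inequality. The second is its mirror image.

(i) Let $U:=\omega_{(y,y']}$, $V:=(\omega_{\le y},\omega_{>y'+g})$ and $\kappa:=P_\ell(U|\omega_{\le y})$. Let $x$ lie in a cell that is central in $(y',y'+g]$. Then $x-Mr\le y\le y'\le x-r$, and $\omega_{>y'+g}$ is a function of $\omega_{>x}$. By \eqref{chain},
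\begin{align*}
 D(\nu_{U,V}\|\nu_V\otimes\kappa)&\le I_\nu(\omega_{\le y'}:\omega_{>x})-I_\nu(\omega_{\le y}:\omega_{>x})\\
 &\qquad+D(\nu\|P_\ell;\omega_{\le y'})-D(\nu\|P_\ell;\omega_{\le y})\ \le\ \Delta .
\end{align*}
Lemma~\ref{lem:transfer} gives $\EE\|\mu(U|V)-\kappa\|\le\eta$. Since $\kappa$ depends on $V$ only through $\omega_{\le y}$, averaging also gives $\EE\|\mu(U|\omega_{\le y})-\kappa\|\le\eta$. The triangle inequality yields the claim.

(ii) Let $y'$ be the right end of $A$. Put $U:=\omega_{(y,y']}$, $V:=\omega_{\le y}$ and $\kappa_0:=R(U|\omega_B)$. Since $R$ is translation invariant, we can use translates of one fixed version of this conditional law for all positions of the pair $A,B$. Let $x$ lie in a cell that is central in $B$. Then
\begin{align*}
 I_\nu(U:\omega_{\le y-g}\,|\,\omega_B)&\le I_\nu(U:\omega_{\le x}\,|\,\omega_{(x,y]})\\
 &=I_\nu(\omega_{\le x}:\omega_{(x,y']})-I_\nu(\omega_{\le x}:\omega_{(x,y]}),
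\end{align*}
where $x+r\le y\le y'\le x+Mr$. Moreover,
\[
 (x-r,x+r]\subseteq B\subseteq(y-g,y']\subseteq(x-Mr,x+Mr].
\]
Hence \eqref{chain} gives $D(\nu_{U,V}\|\nu_V\otimes\kappa_0)\le\Delta$, and Lemma~\ref{lem:transfer} applies. Finally, $\widehat\omega_A$ is obtained from $\widehat\omega_B$ and $U$ by counting points. Let $\kappa$ be the image of $\kappa_0$ under this map.
\end{proof}

We now condition on the configuration to the left of $J$. Let $\theta:=(\ell,J,\omega_{\le0})$, and let $\pi$ be the law of $\omega$ given $\theta$ under $\QQ$. Write $\pi_A$ for the law of $\widehat\omega_A$ under $\pi$. For $n\in\Z$, write $\pi_A^{(n)}$ for the same law with the label lowered by $n$. We fix $\tau:=2g$ and the intervals
\begin{equation}\label{blocks}
 \begin{aligned}
 B_1&:=(3g,4g],&\quad C_1&:=(3g,6g],&\quad A_1&:=(g,8g],\\
 B_2&:=(9g,10g],&C_2&:=(9g,12g],&A_2&:=(7g,14g].
 \end{aligned}
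\end{equation}
Their translates by $t\in[0,2\tau]$ lie in $J$, and
\begin{equation}\label{nested}
 B_i+t\subseteq C_i,\qquad C_i+s\subseteq A_i+t\qquad\text{for }s,t\in[0,\tau],\ i=1,2 .
\end{equation}
Let $\kappa_1$ and $\kappa_2$ be the kernels of Lemma~\ref{lem:predict}(ii) for the pairs $(A_2,B_1)$ and $(A_1,B_2)$. Define the following functions of $\theta$, with $u:=3g$:
\begin{align*}
 e(t)&:=\int\pi_{B_1+t}(\dd\beta)\,\|\kappa_1(\beta)-\pi_{A_2+t}\|+\int\pi_{B_2+t}(\dd\beta)\,\|\kappa_2(\beta)-\pi_{A_1+t}\|,\\
 \bar e&:=\frac1\tau\int_{(0,2\tau]}\dd t\;e(t),\\
 e'&:=\bigl\|\pi_{\omega_{\le u},\,\omega_{>u+g}}-\pi_{\omega_{\le u}}\otimes\pi_{\omega_{>u+g}}\bigr\| .
\end{align*}
The next lemma says that the prediction made from one labelled block, by a rule that does not know its position, agrees with the prediction made from $\theta$.

\begin{lemma}\label{lem:errors}
We have $\EE\,\bar e\le16\eta$ and $\EE\,e'\le2\eta$.
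\end{lemma}

\begin{proof}
The second bound is Lemma~\ref{lem:predict}(i) with $y=0$ and $y'=u$. For the first, fix $t\in(0,2\tau]$. It suffices to show $\EE\,e(t)\le8\eta$.

Let $Z:=\widehat\omega_{A_2+t}$ and $y:=4g+t$. Consider the three laws
\[
 \kappa_1(\widehat\omega_{B_1+t}),\qquad\mu(Z|\omega_{\le y}),\qquad\mu(Z|\omega_{\le0})=\pi_{A_2+t}.
\]
The expected distance between the first two is at most $\eta$, by Lemma~\ref{lem:predict}(ii). That between the last two is at most $2\eta$, by Lemma~\ref{lem:predict}(i), because $Z$ is a function of $\ell$ and $\omega_{>y+g}$. So the first term of $e(t)$ has expectation at most $3\eta$.

Now let $Z:=\widehat\omega_{A_1+t}$ and $z:=9g+t$. Consider the four laws
\[
 \kappa_2(\widehat\omega_{B_2+t}),\qquad\mu(Z|\omega_{>z}),\qquad\mu(Z|\omega_{>z},\omega_{\le0}),\qquad\mu(Z|\omega_{\le0})=\pi_{A_1+t}.
\]
The three consecutive expected distances are at most $\eta$, $2\eta$ and $2\eta$. The first bound is Lemma~\ref{lem:predict}(ii). The second follows from the second inequality in Lemma~\ref{lem:predict}(i), because $Z$ is a function of $\ell$ and $\omega_{>g}$. The third follows from the first inequality there, because $Z$ is a function of $\omega_{\le z-g}$. So the second term of $e(t)$ has expectation at most $5\eta$.
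\end{proof}

\subsection{Periods}

For $s,q\in[0,\tau]\cap\X$, $n\in\Z$ and $i=1,2$, set
\[
 d_i(s;q,n):=\bigl\|\pi_{C_i+s}-\pi^{(n)}_{C_i+s+q}\bigr\| .
\]
We call $(q,n)$ a \emph{period} of $\pi$ if $d_2(0;q,n)\le1/2$. The next lemma shows that such a rough symmetry is automatically an accurate one.

\begin{lemma}\label{lem:period}
Suppose that $\bar e<1/16$, and let $(q,n)$ be a period of $\pi$.
\begin{enumerate}
\item We have $d_i(s;q,n)\le4\bar e<1/4$ for $i=1,2$ and all $s\in[0,\tau]\cap\X$.
\item If $j\in\N$ and $jq\le\tau$, then $(jq,jn)$ is a period.
\item If $q\ge g$, then each of the events $\{\omega((u,u+q])>n\}$ and $\{\omega((u,u+q])<n\}$ has $\pi$-probability at most $1/2+4\bar e+e'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the definition of $\bar e$, there is $t\in(0,\tau]$ with $e(t)+e(t+q)\le2\bar e$. By \eqref{nested}, the laws $\pi_{B_2+t}$ and $\pi^{(n)}_{B_2+t+q}$ have a common part of mass at least $1-d_2(0;q,n)$. We integrate
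\[
 \bigl\|\pi_{A_1+t}-\pi^{(n)}_{A_1+t+q}\bigr\|\le\bigl\|\kappa_2(\beta)-\pi_{A_1+t}\bigr\|+\bigl\|\kappa_2(\beta)-\pi^{(n)}_{A_1+t+q}\bigr\|
\]
against this common part. The same kernel $\kappa_2$ occurs in $e(t)$ and $e(t+q)$, and it commutes with lowering the labels. So the right-hand side integrates to at most $2\bar e$. By \eqref{nested}, the left-hand side is at least $d_1(s;q,n)$. Hence
\begin{equation}\label{boot}
 \bigl(1-d_2(0;q,n)\bigr)\,d_1(s;q,n)\le2\bar e ,
\end{equation}
and therefore $d_1(s;q,n)\le4\bar e$. In particular, $d_1(0;q,n)\le1/2$. Inequality \eqref{boot} also holds with the indices $1$ and $2$ exchanged, which gives $d_2(s;q,n)\le4\bar e$.

(ii) Suppose that $(jq,jn)$ is a period and $(j+1)q\le\tau$. By the triangle inequality and (i),
\[
 d_2\bigl(0;(j+1)q,(j+1)n\bigr)\le d_2(0;jq,jn)+d_2(jq;q,n)<1/2 .
\]
The claim follows by induction.

(iii) The left end of $C_1$ is $u$. By (i), the laws of $\phi(u)$ and $\phi(u+q)-n$ under $\pi$ are therefore within $4\bar e$ of each other. The first variable is a function of $\omega_{\le u}$, and the second is a function of $\ell$ and $\omega_{>u+g}$. So their joint law is within $4\bar e+e'$ of the law of two independent, identically distributed variables. For such a pair, each strict order has probability at most $1/2$.
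\end{proof}

Define the event
\[
 \mathcal{T}:=\begin{cases}
 \bigl\{\omega((u,u+\tau])=0\bigr\}&\text{if }\X=\R,\\[.5ex]
 \bigl\{|\omega((u,u+\tau])-\varrho\tau|>\tau^{3/4}\bigr\}&\text{if }\X=\Z.
 \end{cases}
\]
Under $\PP$, the configuration has the $K$-regular law $P_\ell$ given $(\ell,x)$. Since $\tau\ge L^{1/4}$, Definition~\ref{def:regular} and \eqref{Ha} give
\begin{equation}\label{Tsmall}
 \QQ(\mathcal{T})\le\e^\lambda K\tau^{-1/2}\le KL^{c-1/8}<1/4 .
\end{equation}
We now show that $\QQ(\mathcal{T})$ is in fact larger than $1/4$.

\subsection{Conclusion in the continuum}

For almost every $\theta$, the law $\pi$ has a fixed number of points to the right of $0$, and their positions have a Lebesgue density. Translations are continuous in $L^1$, so $q\mapsto d_2(0;q,0)$ is continuous. It vanishes at $q=0$.

Suppose that $\bar e<1/16$. By Lemma~\ref{lem:period}(i), this function takes no value in $[1/4,1/2]$. Hence $(\tau,0)$ is a period, and Lemma~\ref{lem:period}(iii) gives
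\begin{equation}\label{Tlarge}
 \pi(\mathcal{T})\ge1/2-8\bar e-e' .
\end{equation}
If $\bar e\ge1/16$, then \eqref{Tlarge} is trivially true. Taking expectations and using Lemma~\ref{lem:errors}, we obtain $\QQ(\mathcal{T})\ge1/2-130\eta>1/4$. This contradicts \eqref{Tsmall}.

\subsection{Conclusion on the lattice}

Here continuity is not available. Instead, we show that a short period exists. Let $q_0:=\lfloor\tau^{1/20}\rfloor\ge L^{1/100}$. Let $\mathcal{A}$ be the set of those $\theta$ for which $\bar e<1/16$ and $\pi$ has no period $(q,n)$ with $1\le q\le q_0$.

\begin{lemma}\label{lem:short}
We have $\QQ(\mathcal{A})\le1/100$.
\end{lemma}

\begin{proof}
The idea is that, on $\mathcal{A}$, a block would reveal its own position. For $t\in(0,\tau]$, let $\beta_t$ be the second entry of $\widehat\omega_{B_1+t}$. This is a configuration in $(0,g]$. Let $U_t=U_t(\theta)$ be the set of configurations $\beta$ in $(0,g]$ such that
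\[
 \|\kappa_1(n,\beta)-\pi_{A_2+t}\|<1/4\qquad\text{for some }n\in\Z .
\]
By Markov's inequality, $\pi(\beta_t\in U_t)\ge1-4e(t)$. Hence the function
\[
 f(\ell,J,\omega):=1_{\mathcal{A}}(\theta)\,\frac1\tau\sum_{t=1}^\tau1_{U_t}(\beta_t)\in[0,1]
\]
satisfies
\begin{equation}\label{flow}
 \EE f\ge\EE\bigl[1_{\mathcal{A}}(1-4\bar e)\bigr]\ge\tfrac34\,\QQ(\mathcal{A}).
\end{equation}

Suppose that $\beta\in U_t\cap U_{t+q}$, with labels $n_1$ and $n_2$. Since $\kappa_1$ commutes with shifts of the labels,
\[
 \bigl\|\pi_{A_2+t}-\pi^{(n_2-n_1)}_{A_2+t+q}\bigr\|<1/2 .
\]
By \eqref{nested}, $(q,n_2-n_1)$ is then a period. So, for $\theta\in\mathcal{A}$, any $q_0$ consecutive sets $U_t$ are pairwise disjoint. Writing $R_g$ for the restriction of $R$ to $(0,g]$, we conclude that
\begin{equation}\label{Rsmall}
 \frac1\tau\sum_{t=1}^\tau R_g(U_t)\le\frac2{q_0}\qquad\text{for }\theta\in\mathcal{A}.
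\end{equation}

Now fix $(\ell,x)$ with $\iota=1$. Then $\theta$ is a function of $\omega_{\le x}$, and $\beta_t$ is a function of the restriction of $\omega_{>x}$ to $W_x$. Since $R$ is translation invariant,
\[
 D(\nu_{\theta,\beta_t}\,\|\,\nu_\theta\otimes R_g)\le I_\nu(\omega_{\le x}:\omega_{>x})+D(\nu\|R;\omega_{W_x})=:\Theta
\]
for every $t$. By \eqref{Hb} and \eqref{Hc}, $\EE\,\Theta\le2\lambda$.

We apply the entropy inequality $\int\psi\,\dd m'\le D(m'\|m'')+\ln\int\e^\psi\,\dd m''$. Let $t$ be uniform on $(0,\tau]$, and let $m'$ and $m''$ be the laws of $(t,\theta,\beta)$ obtained from $\nu_{\theta,\beta_t}$ and from $\nu_\theta\otimes R_g$. Take $\psi:=1_{\mathcal{A}}(\theta)\,1_{U_t}(\beta)\ln q_0$. By \eqref{Rsmall}, we get
\[
 \int f\,\dd\nu\le\frac{\Theta+\ln3}{\ln q_0}.
\]
We integrate over $\{\iota=1\}$ and use \eqref{digit}:
\[
 \EE f\le M\int f\,\dd m_1+2M\sqrt\varepsilon\le\frac{100M\,(2c\ln L+\ln3)}{\ln L}+\eta\le\frac1{200}.
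\]
Together with \eqref{flow}, this proves the lemma.
\end{proof}

Suppose that $\theta\notin\mathcal{A}$ and $\bar e<1/16$. Then $\pi$ has a period $(q,n)$ with $1\le q\le q_0$. Put $j:=\lfloor\tau/q\rfloor$. By Lemma~\ref{lem:period}(ii), $(jq,jn)$ is a period, and $g\le\tau-q_0<jq\le\tau$. Outside $\mathcal{T}$ we have
\[
 \bigl|\omega((u,u+jq])-\varrho jq\bigr|\le\tau^{3/4}+Kq_0 .
\]
On the other hand, the condition on $\varrho$ in Definition~\ref{def:regular} gives
\[
 |\varrho jq-jn|\ge\frac{\tau}{2q_0}\cdot\frac1{Kq_0^2}\ge\frac{\tau^{17/20}}{2K}>\tau^{3/4}+Kq_0 .
\]
So, outside $\mathcal{T}$, the number $\omega((u,u+jq])-jn$ is non-zero and has the sign of $\varrho q-n$. Lemma~\ref{lem:period}(iii) therefore yields \eqref{Tlarge}.

Thus \eqref{Tlarge} holds for almost all $\theta\notin\mathcal{A}$. By Lemmas~\ref{lem:errors} and~\ref{lem:short},
\[
 \QQ(\mathcal{T})\ge1/2-130\eta-1/100>1/4 .
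\]
This contradicts \eqref{Tsmall} and completes the proof of Proposition~\ref{prop:core}.\qed

\section{Proof of Lemma \ref{lem:regular}}\label{sec:regular}

All the states in question have a definite particle number. In the continuum their positions have a Lebesgue density, and on the lattice a site carries at most $\mathsf{s}$ particles. It remains to prove the two estimates in Definition~\ref{def:regular}.

\subsection{The continuum}

A large empty interval is unlikely, because filling it would lower the energy. By hypothesis, there are a length $r_1$ and a normalised state $\chi$ in $(0,r_1)$, with definite particle number, whose energy with respect to $H-E\Nn$ is $-\varepsilon_0<0$.

Let $\Phi$ be one of the ground states in the lemma, with energy $\Omega$. Let $A$ be an interval in the container with centre $z$ and length $2h$, where $h>h_0:=r_0+r_1/2$. Let $F$ be the function of the particle positions which depends only on the distance from $z$ to the nearest particle, as follows. It equals $0$ if this distance is at most $h_0$, equals $1$ if it is at least $h$, and is linear in between. Then $F$ is symmetric and Lipschitz, with $|\nabla F|\le(h-h_0)^{-1}$.

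The eigenvalue equation for $\Phi$ gives, in the sense of quadratic forms,
\begin{equation}\label{ims}
 \langle F\Phi,(H-E\Nn-\Omega)F\Phi\rangle=\bigl\|\,|\nabla F|\,\Phi\bigr\|^2\le(h-h_0)^{-2}.
\end{equation}
Let $\chi_z$ be the translate of $\chi$ centred at $z$. The particles of $\chi_z$ are farther than $r_0$ from those of $F\Phi$. So the trial state $F\Phi\wedge\chi_z$ has norm $\|F\Phi\|$, and the energies of its two factors add. Its energy is at least $\Omega\|F\Phi\|^2$, so \eqref{ims} implies
\[
 0\le(h-h_0)^{-2}-\varepsilon_0\|F\Phi\|^2 .
\]
Since $F=1$ when $A$ is empty, we obtain
\[
 P_\Phi\bigl(\omega(A)=0\bigr)\le\varepsilon_0^{-1}(h-h_0)^{-2}.
\]
Together with the trivial bound $1$ for $h\le2h_0$, this proves Definition~\ref{def:regular}(i), with $K$ depending only on $\varepsilon_0$ and $h_0$.

\subsection{The lattice}

Let $C_0$ be the sum of the norms of all terms $h_X$ that cross a given bond. Then $|\Omega_{\ell+\ell'}-\Omega_\ell-\Omega_{\ell'}|\le C_0$ at every Fermi energy. By subadditivity and superadditivity, the pressure exists and
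\begin{equation}\label{fekete}
 |\Omega_\ell(E')+p(E')\,\ell|\le C_0\qquad\text{for all }\ell\in\N,\ E'\in\R .
\end{equation}
The function $\varrho$ is bounded and differentiable at $E$. So there is $K_0>0$ such that, with $\varrho=\varrho(E)$,
\[
 p(E+t)\le p(E)+\varrho t+K_0t^2\qquad\text{for all }t\in\R .
\]

Let $A$ be an interval, and let $\Nn_A$ be the number of particles in $A$. On the subspace where $\Nn_A=n$, the bound \eqref{fekete} at $E'=E+t$ gives
\[
 H_A-E\Nn_A\ge-p(E)|A|-C_0+t\,(n-\varrho|A|)-K_0t^2|A| .
\]
We optimise over $t$ for each $n$. Since $H_A$ commutes with $\Nn_A$, this yields
\[
 H_A-E\Nn_A\ge-p(E)|A|-C_0+\frac{(\Nn_A-\varrho|A|)^2}{4K_0|A|}.
\]
Now let $A\subseteq(0,\ell]$. Cutting the two bonds at the ends of $A$ changes the Hamiltonian by at most $2C_0$ in norm. Applying \eqref{fekete} to the two remaining pieces, we arrive at
\begin{equation}\label{stiff}
 H_{(0,\ell]}-E\Nn\ge-p(E)\,\ell-5C_0+\frac{(\Nn_A-\varrho|A|)^2}{4K_0|A|}.
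\end{equation}

The Hamiltonian on the ring differs from $H_{(0,\ell]}$ by at most $C_0$ in norm. So, in each of the ground states in the lemma, the left-hand side of \eqref{stiff} has expectation at most $\Omega_\ell(E)+2C_0\le-p(E)\ell+3C_0$. It follows that
\[
 \bigl\langle\Phi,(\Nn_A-\varrho|A|)^2\,\Phi\bigr\rangle\le32\,K_0C_0\,|A| .
\]
Together with \eqref{dioph}, this proves Definition~\ref{def:regular}(ii).\qed

\end{document}
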